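\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Semipositive Classes on Calabi-Yau Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, on a Calabi-Yau manifold with finite fundamental group, no nonzero rigid $(1,1)$-class contains a smooth semipositive form. The main step shows that the Monge-Amp\`ere foliation of any closed semipositive form on a Calabi-Yau manifold is holomorphic, with no assumption on its leaves. Under the cone conjecture, and in particular on projective hyperk\"ahler manifolds with $b_2\geq 6$, we deduce that a real divisor class is semipositive exactly when it is semiample.
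\end{abstract}

\section{Introduction}

Let $X$ be a compact connected K\"ahler manifold of dimension $n$. A class in $H^{1,1}(X,\R)$ is {\sl semipositive} if it contains a $C^\infty$ form $\alpha\geq0$, and {\sl rigid} if it contains exactly one closed positive current. It is {\sl semiample} if it is a nonnegative real combination of Chern classes of semiample line bundles. We call $X$ {\sl Calabi-Yau} if $c_1(X)=0$ in real cohomology. In this case (\cite{Be}) there is a finite unramified cover
\begin{equation}\label{cover}
\nu\colon T\times Y\to X,\qquad Y=\textstyle\prod Y_i,
\end{equation}
where $T$ is a torus and each $Y_i$ is simply connected and either hyperk\"ahler (always meant irreducible) or projective with special unitary holonomy.

Semipositive classes are nef, and our problem is to decide which nef classes of a Calabi-Yau manifold are semipositive (see \cite{FT1} and the survey \cite{To}). For rational classes this is part of the semiampleness conjecture, proved in the recent preprints \cite{EM}, \cite{O1} for hyperk\"ahler manifolds and \cite{O2} in general. Irrational classes behave differently. Answering a question of Tosatti, Filip and Tosatti (\cite{FT1}) found nef classes on K3 surfaces which are not semipositive. These are eigenvectors of automorphisms, and the proofs rely on the measure of maximal entropy (\cite{CD}, \cite{FT1}, \cite{FT2}; see \cite{Ja} for hyperk\"ahler manifolds). Such classes are rigid (\cite{Ca}). Many more rigid classes are now known, most of them not eigenvectors of any automorphism (\cite{FT3}, \cite{SSV}, \cite{FO}). To our knowledge it was open whether their currents can be smooth, as they are on tori.

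We settle this question in every dimension: {\sl a smooth semipositive form in a rigid class of a Calabi-Yau manifold comes from a constant form on the torus $T$} (Theorem \ref{rigid}). Thus, if $\pi_1(X)$ is finite, no nonzero rigid class is semipositive. If moreover $X$ is projective and satisfies the cone conjecture, in the form (C) of Section 5, we show that {\sl a real divisor class is semipositive if and only if it is semiample} (Theorem \ref{semiample}). Condition (C) holds for projective hyperk\"ahler manifolds with $b_2\geq6$. We do not classify the transcendental classes which are not rigid.

The proofs study the kernel of a closed form $\alpha\geq0$. On the open set where $\alpha$ has maximal rank, the kernel defines a Monge-Amp\`ere foliation (\cite{BK}). Its leaves are complex, but the foliation itself is holomorphic only when the twist tensor of Bedford and Burns (\cite{BB}) vanishes. Following Burns (\cite{Bu}), Kalka and Patrizio (\cite{KP}) showed that a nonzero twist forces a leaf to behave hyperbolically, so that the twist vanishes if the leaves are covered by $\C^k$. We take this idea from them. In our setting nothing is known in advance about the leaves, and we exclude hyperbolic behavior by means of the ambient manifold. The Ahlfors Lemma is replaced by a gradient estimate for the heat flow of K\"ahler metrics in the classes $[\alpha/t+\omega]$, $t\to0$.

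The result (Theorem \ref{holomorphic}) is that the foliation is holomorphic whenever some K\"ahler metric has $\Ric\geq-\kappa\alpha$. It applies to every $\alpha$ on a Calabi-Yau manifold, and to the Ricci kernel foliation of any compact K\"ahler manifold with semidefinite Ricci curvature. Wu and Zheng (\cite{WZ}) treated the latter foliation under a sign condition on the bisectional curvature. Koike (\cite{Ko}) obtained holomorphic foliations from classes of numerical dimension one with more than one smooth semipositive representative.

Section 2 contains preliminaries, and the three theorems are proved in Sections 3, 4 and 5. We write $dd^c=i\partial\bar\partial$ and refer to \cite{De} for standard facts on positive currents.

\section{Twist tensor and normal bundle for a semipositive form}

Fix a K\"ahler form $\omega$ and a smooth closed $(1,1)$-form $\alpha\geq0$ on $X$. Suppose that the maximal rank $p$ of $\alpha$ satisfies $1\leq p<n$, and put
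\[
k=n-p,\qquad m=\alpha^p\wedge\omega^k=\sigma\,\omega^n,\qquad U=\{\sigma>0\}.
\]
We regard $m$ as a measure. The open set $U$ need not be dense or connected. On $U$ the kernel of $\alpha$ is tangent to a smooth foliation $\F$ with complex leaves of dimension $k$.

Let $N=TU/T\F$ be the real normal bundle, and write $N\otimes\C=\N\oplus\overline\N$ according to type. The Bott connection $\nabla_VW=[V,W]\bmod T\F$ is flat along each leaf and preserves $\alpha$. For $V$ of type $(1,0)$ tangent to $\F$, the twist $\mathcal L(V,\overline W)$ is the $\N$-component of $\nabla_V\overline W$. The foliation is holomorphic exactly when $\mathcal L=0$ (\cite{BB}, \cite{KP}).

By a {\sl box} we mean a smooth foliated chart $P\times D$, defined near its closure, where $P\subset\R^{2k}$ and $D\subset\C^p$ are balls and $\alpha=i\sum dy_j\wedge d\bar y_j$. Boxes exist by Darboux's theorem. The coordinates $y_j$ of $D$ need not be holomorphic on $X$. The Hermitian form $-i\alpha(v,\bar v)$ is positive on the span of the $\partial/\partial y_j$ and negative on $\overline\N$. Hence $\overline\N$ has a unique frame of the form
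\begin{equation}\label{frame}
\frac{\partial}{\partial\bar y_j}+\sum_l Z_{lj}\frac{\partial}{\partial y_l},\qquad j=1,\dots,p,
\end{equation}
and the matrix $Z$ has operator norm less than $1$. The twist is the derivative of this period matrix, a familiar point of view (see for instance \cite{Ber}).

\begin{Prop}\label{period}
The matrix $Z$ is holomorphic along the plaques, and $\F$ is holomorphic on the box if and only if $Z$ is constant along them. For almost every $y\in D$, the Bott connection has trivial monodromy on the leaf $L_y\supset P\times\{y\}$, and $Z(\cdot,y)$ extends holomorphically to $L_y$ with norm less than $1$.
\end{Prop}

\begin{proof}
The derivative of (\ref{frame}) along a vector $V$ tangent to $\F$ is $\sum_l(VZ_{lj})\,\partial/\partial y_l$, which lies in $\overline\N$ only if it is zero. If $V$ has type $(0,1)$ it does lie in $\overline\N$, since $T^{0,1}X$ is involutive. If $V$ has type $(1,0)$ its $\N$-component is the twist. This proves the first statement.

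The holonomy transformations from $D$ to itself are germs of countably many local diffeomorphisms. Each of these has differential equal to the identity at the Lebesgue density points of its fixed point set. So the monodromy on $L_y$, which is the linear holonomy, is trivial for almost every $y$. For such $y$ the vectors $\partial/\partial y_j$ extend to parallel sections over $L_y$, and (\ref{frame}) defines $Z$ on the whole leaf.
\end{proof}

The next two facts control the boundary of $U$.

\begin{Prop}\label{logsigma}
There is a constant $C_0$, depending only on $(X,\omega)$, such that $dd^c\log\sigma\geq-C_0\,\omega$ on every leaf.
\end{Prop}

\begin{proof}
Choose holomorphic coordinates in which a piece of the leaf is $\{z_{k+1}=\dots=z_n=0\}$. At its points $\alpha=i\sum_{a,b>k}H_{a\bar b}\,dz_a\wedge d\bar z_b$, so that
\begin{equation}\label{sigma}
\sigma=c\,\det H\,|\Theta|_\omega^2,\qquad \Theta=dz_{k+1}\wedge\dots\wedge dz_n,
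\end{equation}
with $c>0$ constant. The Levi form of $\log\det H$ along the leaf is the squared norm of the twist (\cite{BB}; \cite[Proposition 4.4]{KP}), hence is nonnegative. Since $\Theta$ is holomorphic, $dd^c\log|\Theta|^2_\omega\geq-C_0\omega$, where $C_0$ bounds the curvature of $\Omega^p_X$.
\end{proof}

\begin{Lem}\label{closed}
If a Borel set $E\subset U$ is a union of leaves, then the current $\mathbf 1_E\,\alpha^p$ is closed on $X$.
\end{Lem}

\begin{proof}
In a box this current is pulled back from a current of top degree on $D$, so it is closed on $U$. Let $\theta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. As $|\alpha^p|\leq C\sigma$, the differential of $\theta(\sigma/\delta)\mathbf 1_E\alpha^p$ has mass at most $C\int_{\{\delta\leq\sigma\leq2\delta\}}|d\sigma|\,\omega^n$. This tends to $0$ with $\delta$.
\end{proof}

\section{Monge-Amp\`ere foliations of Calabi-Yau manifolds are holomorphic}

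We keep the notation of Section 2.

\begin{Th}\label{holomorphic}
Let $\alpha\geq0$ be a smooth closed $(1,1)$-form on a compact K\"ahler manifold $(X,\omega)$. If $\Ric(\omega)\geq-\kappa\alpha$ for some $\kappa>0$, then the kernel foliation of $\alpha$ is holomorphic on the open set where $\alpha$ has maximal rank.
\end{Th}

\begin{proof}
The cases $p=0$ and $p=n$ are trivial. Rescaling $\alpha$ and then $\omega$, we may assume that $\kappa=1$ and $\sigma\leq1$. Fix a box $P\times D$, and let $f$ be the real or imaginary part of an entry of $Z$. By Proposition \ref{period} we have to show that $f$ is constant on the plaques. The following lemma transfers $f$ from a leaf to $X$.

\begin{Lem}\label{barrier}
Let $L$ be a leaf on which the Bott connection has trivial monodromy. Let $f\colon L\to[-1,1]$ be pluriharmonic, $K_0\subset L$ compact, and $0<\eta<1$. Then there are $u^+,u^-\in C^\infty(X,\R)$ and $A>0$ such that $u^\pm>\pm f-\eta$ on $K_0$ and, on all of $X$,
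\[
|u^\pm|\leq2,\qquad u^++u^-\leq0,\qquad dd^cu^\pm\geq-\eta\,\omega-A\alpha .
\]
\end{Lem}

\noindent We first derive the theorem from the lemma, which is proved at the end of the section.

\medskip\noindent{\sl The metrics.}
Let $\mu$ be the probability measure proportional to $\omega^n$. For $0<t\leq1$, the theorem of Aubin and Yau (\cite{Ya}) gives a K\"ahler form $\omega_t=\alpha+t\omega+dd^c\varphi_t$ whose normalized volume is $\mu_t=e^{\varphi_t}\mu$. The metric $g_t=\omega_t/t$ belongs to $[\alpha/t+\omega]$ and satisfies
\[
\Ric(g_t)=\Ric(\omega)-dd^c\varphi_t\geq-\omega_t=-t\,g_t .
\]
We have $\sup\varphi_t\geq0$, and $\int(\sup\varphi_t-\varphi_t)\,d\mu\leq C$ because $dd^c\varphi_t\geq-\alpha-\omega$. Thus $\mu\{\varphi_t<-R\}\leq C/R$. Hence, for all $R>0$ and all functions $0\leq\phi\leq3$,
\begin{equation}\label{compare}
\int\phi\,d\mu\leq \frac{3C}{R}+e^R\int\phi\,d\mu_t .
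\end{equation}
Let $\ell_t$ be the trace of $g_t|_{T\F}$ with respect to $\omega|_{T\F}$. Since $\alpha^{p+1}=0$,
\begin{equation}\label{ell}
\int_U\ell_t\,dm=k\int_X g_t\wedge\alpha^p\wedge\omega^{k-1}=k\,m(X).
\end{equation}
Put $\Delta=\tr_{g_t}dd^c$. The heat semigroup $e^{s\Delta}$ preserves positivity and the measure $\mu_t$. The Ricci bound and the reverse Poincar\'e inequality (\cite[Theorem 4.7.2]{BGL}) give, with a universal constant,
\begin{equation}\label{gradient}
|\nabla e^{s\Delta}u|_{g_t}\leq C s^{-1/2}\sup|u|\qquad\text{for }0<s\leq1/t .
\end{equation}

\noindent{\sl The estimate.}
Fix a compact set $D'\subset D$ of points satisfying the last statement of Proposition \ref{period}. Given $s>1$, put $\eta=s^{-2}$. For $y\in D'$ apply the lemma to $L_y$, to the extension of $f(\cdot,y)$, and to $K_0=\overline P\times\{y\}$. By continuity, the resulting functions satisfy $u^\pm>\pm f-\eta$ on $P\times D_y$, for some neighborhood $D_y$ of $y$. Finitely many $D_y$ cover $D'$. Let $A$ be the largest of their constants, choose $t\leq\min(\eta/A,1/s)$, and set
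\[
G=\eta\int_0^s e^{\tau\Delta}\tr_{g_t}(\omega+\alpha/t)\,d\tau\ \geq0 .
\]
As $\omega+\alpha/t$ is cohomologous to $g_t$, we have $\int G\,d\mu_t=n\eta s=n/s$.

Each of our finitely many pairs satisfies $\Delta u^\pm\geq-\eta\tr_{g_t}(\omega+\alpha/t)$, and therefore $e^{s\Delta}u^\pm\geq u^\pm-G$. So the function $v=e^{s\Delta}u^+$ satisfies, on $P\times D_y$,
\[
f-\eta-G\ \leq\ v\ \leq\ -e^{s\Delta}u^-\ \leq\ f+\eta+G .
\]
Also $|v-f|\leq3$, and by (\ref{gradient}) the derivative of $v$ along the plaques is at most $C\sqrt{\ell_t/s}$ in the coordinates of the box. The Poincar\'e inequality on $P$ now yields, for every $y'\in D'$,
\[
\inf_{c\in\R}\int_P|f(x,y')-c|\,dx\leq C\int_{P\times\{y'\}}\Big(\eta+\min(G,3)+\sqrt{\ell_t/s}\Big)\,dx ,
\]
where $C$ depends only on the box.

Integrate this over $D'$. On the box, Lebesgue measure is comparable to both $\mu$ and $m$. As $s\to\infty$, the second term on the right tends to $0$ by (\ref{compare}), and the third by (\ref{ell}). Hence $f(\cdot,y')$ is constant for almost every $y'\in D'$. Since $D\setminus D'$ can have arbitrarily small measure and $f$ is continuous, $f$ is constant on every plaque.
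\end{proof}

\begin{proof}[Proof of Lemma \ref{barrier}]
We begin with a weight on $L$. Choose $\epsilon>0$ with $\epsilon C_0<\eta/4$ and $\epsilon\log\sigma>-\eta/4$ on $K_0$. The set $\Sigma=\{\epsilon\log\sigma\geq-4\}$ is compact in $U$. Fix a complete Riemannian metric on $U$. It induces a complete metric on $L$, and we let $r$ be the distance in $L$ from a fixed point.

Cover $\Sigma$ by finitely many boxes, and let $R$ bound the diameters of their plaques. Take smooth functions $\theta_i\geq0$, compactly supported in these boxes, with sum $1$ near $\Sigma$. Let $c_i(x)$ be the center of the plaque of the $i$-th box through $x$. Then
\[
\varrho(x)=\sum_i\theta_i(x)\,r(c_i(x))
\]
is smooth and nonnegative on $L$. At points of $L\cap\Sigma$ we have $|\varrho-r|\leq R$, and $dd^c\varrho=\sum_i(r\circ c_i-r)\,dd^c\theta_i$ is bounded. Put $\psi=\epsilon\log\sigma-\epsilon'\varrho\leq0$. The set $K=\{\psi\geq-4\}$ lies in $\Sigma$ and is closed and bounded in $L$, hence compact. For small $\epsilon'>0$, Proposition \ref{logsigma} gives
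\[
\psi>-\eta/2\ \text{ on }K_0,\qquad dd^c\psi\geq-(\eta/2)\,\omega|_L\ \text{ on }K .
\]

Next we cut off in the normal directions. Let $L'$ be a relatively compact open neighborhood of $K$ in $L$. A parallel frame of $N|_L$ and the normal exponential map identify an open subset of $U$ with $L'\times\{\xi\in\R^{2p}:|\xi|<r_0\}$, for some $r_0>0$. Along $L'$ the forms $d\xi_j$ are parallel. If $V$ is a vector field tangent to $\F$ and $W$ is any vector field, then along $L'$
\[
V\xi_j=0,\qquad W(V\xi_j)=V\big(d\xi_j(W)\big)-d\xi_j([V,W])=0 .
\]
So $V\xi_j\in\mathcal I^2$, where $\mathcal I$ is the ideal generated by the $\xi_j$. It follows that the first and second derivatives of $|\xi|^2$ along $\F$ belong to $\mathcal I^3$. As the leaves are complex,
\begin{equation}\label{cubic}
\big(dd^c|\xi|^2\big)\big|_{T\F}=O(|\xi|^3).
\end{equation}

Extend $f$ and $\psi$ independently of $\xi$, and put
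\[
w^\pm=\pm f+\psi-M|\xi|^2,\qquad K_M=K\times\{M|\xi|^2\leq4\}.
\]
Outside the compact set $K_M$ we have $w^\pm<-3$. On $K_M$ the term $M|\xi|^2$ contributes $O(M^{-1/2})$ to $dd^cw^\pm|_{T\F}$, by (\ref{cubic}). For large $M$, therefore, $dd^cw^\pm+\eta\omega$ is positive definite on $T\F=\ker\alpha$ at all points of $K_M$. By compactness there is $A>0$ with $dd^cw^\pm+\eta\omega+A\alpha\geq0$ on $K_M$.

Finally, let $\chi$ be a smooth convex function with $\chi(s)=-2$ for $s\leq-3$ and $\chi(s)=s$ for $s\geq-1$. Define $u^\pm=\chi(w^\pm)$, extended by $-2$ to the rest of $X$. The bound on $dd^cu^\pm$ follows from $0\leq\chi'\leq1$ and $\chi''\geq0$. The other properties follow from $w^\pm\leq\chi(w^\pm)\leq\chi(\pm f)=\pm f$.
\end{proof}

\section{Rigid semipositive forms come from tori}

From now on $X$ is Calabi-Yau and $\omega$ is Ricci-flat. In the three propositions of this section, $\alpha\geq0$ is a nonzero smooth closed form {\sl whose class is rigid}. Then $p<n$, since otherwise we could add to $\alpha$ the $dd^c$ of a small bump function. By Theorem \ref{holomorphic}, $\F$ is holomorphic.

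\begin{Prop}\label{ergodic}
If a Borel set $E\subset U$ is a union of leaves, then $m(E)$ is $0$ or $m(X)$. In particular, a continuous function on $U$ which is constant along the leaves is constant.
\end{Prop}

\begin{proof}
Otherwise $m(E)>0$ and $\lambda m(E)<m(X)$ for some $\lambda>1$. Given a compact set $K\subset E$, choose a smooth positive volume form $v$ of mass $m(X)$ with $v\geq\lambda m$ on $K$. By Yau's theorem (\cite{Ya}) there are K\"ahler forms $\omega_t\in[\alpha+t\omega]$ with $\omega_t^n$ proportional to $v$. Expanding $\int(\alpha+t\omega)^n$, we see that $\omega_t^n\geq\binom np t^kv$. By rigidity, $\omega_t\to\alpha$ as currents when $t\to0$.

On $U$, let $\omega'$ be the form which agrees with $\omega$ on $T\F$ and whose kernel is the orthogonal complement $T\F^\perp$. The Hermitian metric $\alpha+t\omega'$ has volume form $\binom npt^km$. The trace of $\omega_t$ with respect to it is $\ell_t+b_t$. Here $\ell_t$ is the trace of $\omega_t/t$ with respect to $\omega$ on $T\F$, and $b_t$ is the trace of $\omega_t$ with respect to $\alpha$ on $T\F^\perp$. The inequality of arithmetic and geometric means gives
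\[
n\lambda^{1/n}\leq\ell_t+b_t\qquad\text{on }K .
\]
By Lemma \ref{closed},
\[
\int_E\ell_t\,dm=\frac kt\int_E\omega_t\wedge\alpha^p\wedge\omega^{k-1}=k\,m(E).
\]
The positive measures $b_t\,m$ converge weakly to $p\,m$ on $U$, so $\limsup\int_Kb_t\,dm\leq p\,m(K)$. Hence $n\lambda^{1/n}m(K)\leq n\,m(E)$, which is false when $m(K)$ is close to $m(E)$.
\end{proof}

Locally $\F$ is given by a holomorphic submersion to $\C^p$, and $\alpha$ is the pull-back of a K\"ahler metric $(H_{a\bar b})$. The Ricci forms $-dd^c\log\det H$ of these transverse metrics define a closed form $\rho$ on $U$.

\begin{Prop}\label{homogeneous}
We have $-C_1\alpha\leq\rho\leq C_1\alpha$ for some $C_1>0$. Moreover, the sheaf of holomorphic sections of $\det\N$ contains a nonzero locally constant sheaf $\mathcal W$ of finite dimensional complex vector spaces.
\end{Prop}

\begin{proof}
Let $R$ be the curvature tensor of the transverse metric. Every $U(p)$-invariant polynomial in $R,\nabla R,\dots,\nabla^jR$ defines a smooth function on $U$, which is constant by Proposition \ref{ergodic}. In particular $\rho$ has constant norm with respect to $\alpha$. Since invariant polynomials separate the orbits of a compact group, the components of $(R,\dots,\nabla^jR)$ in unitary frames form a single $U(p)$-orbit, for each $j$.

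By the theorem of Singer and Nomizu (\cite{Si}, \cite{No}), in its unitary form, the germs of Killing fields preserving the complex structure then form a locally constant sheaf of finite rank and span every tangent space. We recall the reason. Consider the pairs $(v,A)$, with $v$ a tangent vector and $A$ skew-Hermitian, such that $\nabla_v\nabla^jR=A\cdot\nabla^jR$ for all $j$. By the orbit condition they form a vector bundle which maps onto the tangent bundle. The Killing connection preserves this bundle and is flat on it, and its parallel sections are the fields in question.

The $(1,0)$-parts of these fields pull back to holomorphic sections of $\N$. We let $\mathcal W$ be spanned by their $p$-fold exterior products.
\end{proof}

We shall need the following consequence of known results.

\begin{Lem}\label{psef}
If $Q$ is a line bundle on a Calabi-Yau manifold $X$ and $H^0(X,\Omega^p_X\otimes Q)\neq0$, then $c_1(Q)$ contains a closed positive current.
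\end{Lem}

\begin{proof}
We may work on the cover (\ref{cover}). Since $H^1(Y_i,\mathcal O)=0$, the bundle $Q$ is an exterior tensor product there, and the K\"unneth formula reduces us to a single factor. On a torus $\Omega^p$ is trivial, so $Q$ has a section. On a hyperk\"ahler manifold, $-c_1(\mathcal E)$ is pseudoeffective for every coherent subsheaf $\mathcal E$ of a tensor power of the tangent bundle (\cite{Ve}), and we take $\mathcal E=Q^{-1}$. On a projective manifold with pseudoeffective canonical bundle, torsion-free quotients of tensor powers of $\Omega^1$ have pseudoeffective determinant (\cite{CP}). We apply this to the image of the nonzero map $\Omega^{n-p}\simeq(\Omega^p)^*\to Q$.
\end{proof}

The next step uses the smoothness of $\alpha$ at the points outside $U$.

\begin{Prop}\label{extension}
The set $S=X\setminus U$ is analytic of codimension at least $2$. The bundle $\det\N^*$ extends to an invertible subsheaf $Q^{-1}$ of $\Omega^p_X$. The form $\rho$, extended by zero, is the only closed positive current in $2\pi c_1(Q)$.
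\end{Prop}

\begin{proof}
Since $\F$ is holomorphic, (\ref{sigma}) now holds on open subsets of $U$. Hence $dd^c\log\sigma\geq-\rho-C_0\omega\geq-C\omega$ on $U$. The functions $\max(\log\sigma,-j)$ are constant near $S$, so they are $C\omega$-plurisubharmonic on $X$, and so is their limit $\log\sigma$. As $\sigma$ is smooth, $\log\sigma$ has Lelong number at least $1$ at every point of $S$, and $0$ elsewhere. By Siu's theorem $S$ is analytic.

The Skoda-El Mir theorem, applied to $C_1\alpha-\rho$, shows that $\rho$ is closed on $X$. Its coefficients are bounded, so locally $\rho=dd^cr$ with $r$ continuous.

In a coordinate ball of $X$ write $\alpha^p=i^{p^2}\sum a_{I\bar J}\,dz_I\wedge d\bar z_J$. Locally on $U$ we have $a_{I\bar J}=p!\det H\,\Theta_I\overline{\Theta_J}$, where $\Theta=\sum\Theta_Idz_I$ is holomorphic. Fix $J$ with $a_{J\bar J}\not\equiv0$. The argument used for $\sigma$ shows that $\log a_{J\bar J}$ is quasi-plurisubharmonic and that $S_J=\{a_{J\bar J}=0\}$ is analytic. The functions
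\[
f_I=a_{I\bar J}/a_{J\bar J}=\Theta_I/\Theta_J
\]
are holomorphic off $S_J$. By Skoda's integrability theorem, $|f_I|^\epsilon$ is integrable near any given point for some $\epsilon>0$. The submean inequality gives $|f_I|^\epsilon\leq C\operatorname{dist}(\cdot,S_J)^{-2n}$, so $f_I$ is meromorphic.

Clearing denominators and common factors in $\sum f_Idz_I$, we obtain near each point of $X$ a holomorphic $p$-form $\Theta'$ which spans $\det\N^*$ on $U$ and vanishes only in codimension at least $2$. It is unique up to a unit. These forms generate the sheaf $Q^{-1}$.

Put $\phi=\log\sigma-\log|\Theta'|^2_\omega$. The local functions $e^\phi$ define a singular metric on $Q$. The function $\phi+r$ is pluriharmonic off $S$, and tends to $-\infty$ at the points of $S$ where $\Theta'\neq0$. It therefore extends plurisubharmonically, first across these points and then across $\{\Theta'=0\}$. Thus
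\[
-dd^c\phi=\rho-\Gamma\ \in\ 2\pi c_1(Q),
\]
where $\Gamma$ is a closed positive current supported on $S$.

Let $\Psi$ be any closed positive current in $2\pi c_1(Q)$. One exists by Lemma \ref{psef}. The current $(C_1\alpha-\rho)+\Gamma+\Psi$ is positive and lies in $C_1[\alpha]$. By rigidity it equals $C_1\alpha$, that is, $\rho=\Gamma+\Psi$. As $\rho$ has no mass on $S$, we get $\Gamma=0$ and $\Psi=\rho$. Finally, $\phi+r$ is now pluriharmonic, hence finite, so $S\subset\{\Theta'=0\}$.
\end{proof}

We come to the main result.

\begin{Th}\label{rigid}
Let $\alpha\geq0$ be a smooth closed $(1,1)$-form on a Calabi-Yau manifold $X$. Then $[\alpha]$ is rigid if and only if, on the cover (\ref{cover}), $\nu^*\alpha$ is the pull-back of a translation invariant form on $T$ whose kernel foliation has dense leaves. In particular, if $\pi_1(X)$ is finite, the only rigid semipositive class is $0$.
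\end{Th}

\begin{proof}
Suppose that $[\alpha]$ is rigid. We may assume $\alpha\neq0$. Since $S$ has codimension at least $2$, the fundamental group of $\nu^{-1}(U)$ is that of $T\times Y$, which is abelian. So the monodromy of $\nu^{-1}\mathcal W$ has a common eigenvector. This is a nonzero holomorphic section, over $\nu^{-1}(U)$, of the tensor product of $\nu^*Q$ with a flat line bundle on $T\times Y$. It extends by Hartogs' theorem. The direct image of its divisor, multiplied by $2\pi/\deg\nu$, is a closed positive current in $2\pi c_1(Q)$, and hence equals $\rho$. But $\rho$ has bounded coefficients, so $\rho=0$.

The metric $e^\phi$ on $Q$ is therefore smooth and flat. As $\omega$ is Ricci-flat, Bochner's formula shows that the section of $\Omega^p_X\otimes Q$ given by $Q^{-1}\subset\Omega^p_X$ is parallel. Its squared norm is $\sigma$ and its kernel is $T\F$. Hence $U=X$ and $T\F$ is parallel.

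A continuous function on $T\times Y$ which is constant along the lifted leaves is constant. Indeed, the elementary symmetric functions of its values on the fibers of $\nu$ are constant by Proposition \ref{ergodic}, so it takes finitely many values.

The metric $\nu^*\omega$ is the product of a flat metric on $T$ and of metrics with irreducible holonomy on the $Y_i$. So $\nu^*T\F$ is the sum of a constant subbundle $V$ of the tangent bundle of $T$ and of some of the $TY_i$. By the previous paragraph, every $TY_i$ occurs and $V$ has dense leaves. Thus $\nu^*\alpha$ descends to a closed form on $T$ with kernel $V$. This form is invariant under translations along $V$, and by density under all translations.

The converse is the argument of \cite[Section 1.2]{SSV}. If $\alpha+dd^cu\geq0$, then $u$ is constant on the leaf through a maximum point. That leaf is dense and $u$ is upper semicontinuous, so $u$ is constant.
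\end{proof}

\section{Semipositive real divisors}

We first recall a criterion for rigidity, which goes back to \cite{Ca} and \cite{FT1}.

\begin{Lem}\label{contract}
Let $a$ be a nef class on a Calabi-Yau manifold $X$. Let $h_j\colon X_j\to X$ be biholomorphisms, where the Ricci-flat manifolds $(X_j,\omega_j)$ belong to a smooth family and their parameters stay in a compact set. If $h_j^*a\cdot[\omega_j]^{n-1}\to0$, then $a$ is rigid.
\end{Lem}

\begin{proof}
Two closed positive currents in $a$ differ by $dd^cu$, where $u$ has mean zero. Biholomorphisms preserve the normalized Ricci-flat volumes, and the Green operators of the $X_j$ are uniformly bounded from measures to $L^1$. Hence $\|u\|_{L^1}=\|u\circ h_j\|_{L^1}\leq C\,h_j^*a\cdot[\omega_j]^{n-1}\to0$.
\end{proof}

\begin{Cor}\label{examples}
Let $X$ be Calabi-Yau with finite fundamental group. A nonzero nef class $a$ is not semipositive in either of the following cases:

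\smallskip\noindent
{\rm(i)} $h^*a=\lambda a$ for an automorphism $h$ and some $\lambda\neq1$;

\noindent
{\rm(ii)} $X$ is hyperk\"ahler with $b_2\geq7$, $a^n=0$, and $a$ vanishes on no nonzero element of $H_2(X,\mathbb Q)$.
\end{Cor}

\begin{proof}
The class is rigid, by Lemma \ref{contract} in case (i) and by \cite[Theorem 2.1]{SSV} in case (ii). Apply Theorem \ref{rigid}.
\end{proof}

To treat all real divisor classes we need a variant of Theorem \ref{holomorphic}.

\begin{Prop}\label{bounded}
Let $X^0$ be a nonempty Zariski open subset of a projective Calabi-Yau manifold $X$. Let $\beta$ be a smooth closed $(1,1)$-form of constant rank on $X^0$ with $0\leq\beta\leq C\omega$. Then the kernel foliation of $\beta$ is holomorphic.
\end{Prop}

\begin{proof}
We repeat Section 3 with $\beta$ in place of $\alpha$ and $U=X^0$. Propositions \ref{period} and \ref{logsigma} remain valid, and two changes are needed.

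First, let $\tau=\sum|s_i|^2$, where the $s_i$ are sections of a Hermitian line bundle with common zero set $X\setminus X^0$. As $\sigma$ is bounded, $\sigma\tau$ extends continuously by zero to $X$, and we may assume $\sigma\tau\leq1$. Also $dd^c\log(\sigma\tau)\geq-C\omega$ on the leaves. So Lemma \ref{barrier} holds, with $\sigma\tau$ replacing $\sigma$ in its proof.

Second, by the Skoda-El Mir theorem $\beta$ is a closed current on $X$. Its local potentials are continuous and lie in $W^{2,q}$ for every $q<\infty$. Hence $[\beta]+t[\omega]$ is a K\"ahler class, by Richberg's theorem. By approximation in $W^{2,q}$, integrals of products of $\beta$ and smooth closed forms can be computed in cohomology. We take for $\omega_t$ the Ricci-flat metric in $[\beta]+t[\omega]$, so that $\mu_t=\mu$. The rest of the proof is unchanged.
\end{proof}

For a projective Calabi-Yau manifold $X$, consider the following condition.
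\begin{quote}
(C) There are finitely many semiample line bundles, with classes $\lambda_1,\dots,\lambda_N\neq0$, such that every ample real class is of the form $g^*\sum c_i\lambda_i$ with $g\in\operatorname{Aut}(X)$ and $c_i\geq0$.
\end{quote}
It follows from the Morrison-Kawamata conjecture for the nef cone together with the semiampleness of nef line bundles (\cite{O2}). For K3 surfaces it is classical (\cite{St}). For hyperk\"ahler manifolds with $b_2\geq6$ it holds because the cone conjecture is true (\cite{AV}) and nef line bundles are semiample (\cite{EM}, \cite{O1}). The preprints \cite{EM}, \cite{O1}, \cite{O2} are used only to verify (C).

\begin{Th}\label{semiample}
Let $X$ be a projective Calabi-Yau manifold with finite fundamental group which satisfies {\rm(C)}. A real divisor class on $X$ is semipositive if and only if it is semiample.
\end{Th}

\begin{proof}
Semiample classes are clearly semipositive. Conversely, let $\alpha\geq0$ be a smooth form in a real divisor class $a$.

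\medskip\noindent{\sl Step 1: a decomposition of $a$.}
Fix an ample integral class $\lambda_0$ and write $a+\lambda_0/j=g_j^*\sum_ic_{ij}\lambda_i$. Nonzero integral nef classes have degree at least $1$, and only finitely many have degree below a given bound. Passing to a subsequence, we may thus assume that $c_{ij}\to c_i$ and that $g_j^*\lambda_i=\lambda_i'$ is independent of $j$ whenever $c_i>0$. Then
\[
a=a_0+a_1,\qquad a_0=\sum_{c_i>0}c_i\lambda_i',
\]
with $a_0$ semiample and $a_1$ nef. Let $g$ be the first term of the subsequence, and choose automorphisms $h_j$ with $h_j^*=g^*(g_j^*)^{-1}$. They fix each $\lambda_i'$, and $h_j^*(a_1+\lambda_0/j)\to0$. Both summands are nef, so $h_j^*a_1\to0$. We shall prove that $a_1=0$.

If $a_0=0$, this follows from Lemma \ref{contract} and Theorem \ref{rigid}. Otherwise let $\pi\colon X\to B$ be the fibration, with connected fibers, defined by $\lambda=\sum\lambda_i'$. Put $e=\dim B\geq1$ and $l=n-e$. Let $B^0$ be the set of smooth points of $B$ over which $\pi$ is a submersion, and $X^0=\pi^{-1}(B^0)$. The fibers $F$ over $B^0$ are Calabi-Yau, their Ricci-flat metrics in $[\omega]|_F$ vary smoothly, and $a_0|_F=0$.

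\medskip\noindent{\sl Step 2: the restriction to the fibers.}
Suppose $l>0$. The $h_j$ act on $B^0$ and preserve the finite measure $\pi_*\omega^n$. By Fatou's lemma, for almost every $b\in B^0$ a subsequence of $h_j^{-1}(b)$ stays in a compact subset of $B^0$. By Lemma \ref{contract}, $a|_F$ is rigid for almost every fiber $F$. On these fibers Theorem \ref{rigid} shows that $\alpha|_F$ is parallel, that its kernel has dense leaves, and that its transverse metric is flat.

By continuity $\alpha|_F$ is parallel on all fibers over $B^0$. Its rank is then the largest $r$ with $\int_F\alpha^r\wedge\omega^{l-r}\neq0$, which does not depend on $F$. If $l=0$ we put $r=0$.

\medskip\noindent{\sl Step 3: $r=0$.}
Suppose $r\geq1$. On $X^0$, let $TF$ denote the vertical tangent bundle, $\mathcal H$ its orthogonal with respect to $\alpha$, and $\mathcal G=TF\cap\mathcal H$. Since $\alpha\geq0$, we have $\mathcal G\subset\ker\alpha$ and $TF+\mathcal H=TX^0$. Hence
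\[
\alpha=\beta+\gamma,
\]
where $\beta,\gamma\geq0$ are the smooth $(1,1)$-forms determined by $\ker\beta=\mathcal H$ and $\ker\gamma\supset TF$. The rank of $\beta$ is $r$.

Local flows tangent to $\mathcal G$ preserve $\alpha$ and $\pi$, and therefore $\gamma$. As the leaves of $\mathcal G$ are dense in almost every fiber, $\gamma=\pi^*\gamma_B$ for a form $\gamma_B$ on $B^0$. Differentiating $\beta^{r+1}=0$ gives $\beta^r\wedge\pi^*d\gamma_B=0$. Since $\beta^r|_F\neq0$, we get $d\gamma_B=0$, so $\beta$ is closed.

As $\beta\leq\alpha$, Proposition \ref{bounded} shows that $\mathcal H$ is a holomorphic foliation. The fibers are transverse to it, so its transverse metric is flat by Step 2. Thus locally $\beta=i\sum dw_j\wedge d\bar w_j$ with $w_1,\dots,w_r$ holomorphic, and Bochner's formula gives
\[
\tr_\omega dd^c(\tr_\omega\beta)=\sum|\nabla dw_j|^2 .
\]
The bounded subharmonic function $\tr_\omega\beta$ extends across the analytic set $X\setminus X^0$, so it is constant and $dw_1$ is parallel. The metric $\omega$ is real analytic, so $dw_1$ continues to a nonzero parallel $1$-form on the universal cover of $X$. This is impossible, since that cover is compact and simply connected.

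\medskip\noindent{\sl Step 4: $a_1=0$.}
We now know that $\alpha|_{X^0}$ is pulled back from $B^0$. Represent $\lambda$ by $\pi^*\omega_B$, where $\omega_B$ is a multiple of a Fubini-Study form on $B$. By Fubini's theorem, $a\cdot\lambda^{e-1}\cdot[\omega']^l=c\int_F\omega'^{\,l}$ for every K\"ahler form $\omega'$, with $c$ independent of $\omega'$. Taking $\omega'=(h_j^{-1})^*\omega$, we find
\[
h_j^*a\cdot\lambda^{e-1}\cdot[\omega]^l=a\cdot\lambda^{e-1}\cdot[\omega]^l .
\]
Letting $j\to\infty$ gives $a_1\cdot\lambda^{e-1}\cdot[\omega]^l=0$. The form $\pi^*\omega_B^{e-1}\wedge\omega^l$ is strictly positive on $X^0$. So a closed positive current in $a_1$ is supported on $X\setminus X^0$, and is therefore an effective real divisor. Its pull-backs by the $h_j$ have the same multiplicities, while their degrees tend to $0$. Hence the divisor is zero, and $a=a_0$.
\end{proof}

\noindent{\bf Remark.} The hypotheses of Theorems \ref{holomorphic} and \ref{rigid} cannot be dropped. On a smooth nonisotrivial family of polarized abelian varieties over a compact curve, the Betti form is closed and semipositive and its kernel is not holomorphic. Mumford's ruled surface carries a rigid class with a smooth semipositive representative (see \cite[Section 3]{FT1}).

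In Theorem \ref{rigid}, smoothness is needed on all of $X$. On a Kummer surface the form $i\,dz\wedge d\bar z$ of the torus becomes $i\,ds\wedge d\bar s/(4|s|)$, where $s=z^2$ is a local equation of an exceptional curve at its general point. So the eigencurrents of Kummer automorphisms are smooth only off the exceptional curves, as Corollary \ref{examples} requires. The passing statement about their smoothness in \cite[Section 3]{FT1} has to be read in this sense.

Finally, Theorem \ref{semiample} does not extend to transcendental classes. The K3 surfaces of \cite{KU} contain an annulus bundle in a nontorsion unitary flat line bundle over an elliptic curve. If $w$ is a flat fiber coordinate and $\theta\geq0$ is a bump function, then $\theta(|w|)\,i\,dw\wedge d\bar w$ is a global semipositive form whose leaves are dense in real $3$-tori. Its class does not come from any fibration.

\begin{thebibliography}{99}
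\small

\bibitem{AV} E. Amerik, M. Verbitsky, {\it Morrison-Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem{BGL} D. Bakry, I. Gentil, M. Ledoux, {\it Analysis and Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem{Be} A. Beauville, {\it Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).

\bibitem{BB} E. Bedford, D. Burns, {\it Holomorphic mapping of annuli in $\C^n$ and the associated extremal function}, Ann. Scuola Norm. Sup. Pisa 6 (1979).

\bibitem{BK} E. Bedford, M. Kalka, {\it Foliations and complex Monge-Amp\`ere equations}, Comm. Pure Appl. Math. 30 (1977).

\bibitem{Ber} B. Berndtsson, {\it Long geodesics in the space of K\"ahler metrics}, Anal. Math. 48 (2022).

\bibitem{Bu} D. Burns, {\it Curvatures of Monge-Amp\`ere foliations and parabolic manifolds}, Ann. of Math. 115 (1982).

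\bibitem{CP} F. Campana, M. P\u aun, {\it Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem{Ca} S. Cantat, {\it Dynamique des automorphismes des surfaces K3}, Acta Math. 187 (2001).

\bibitem{CD} S. Cantat, C. Dupont, {\it Automorphisms of surfaces: Kummer rigidity and measure of maximal entropy}, J. Eur. Math. Soc. 22 (2020).

\bibitem{De} J.-P. Demailly, {\it Complex Analytic and Differential Geometry}, online book, 2012.

\bibitem{EM} P. Engel, M. Mauri, {\it Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.

\bibitem{FT1} S. Filip, V. Tosatti, {\it Smooth and rough positive currents}, Ann. Inst. Fourier 68 (2018); arXiv:1709.05385.

\bibitem{FT2} S. Filip, V. Tosatti, {\it Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics}, Amer. J. Math. 143 (2021).

\bibitem{FT3} S. Filip, V. Tosatti, {\it Canonical currents and heights for K3 surfaces}, Camb. J. Math. 11 (2023).

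\bibitem{FO} X. Fu, Z. Ouyang, {\it Rigid and nonrigid isotropic nef classes on K3 surfaces}, arXiv:2609.33632.

\bibitem{Ja} S. Jang, {\it Kummer rigidity for hyperk\"ahler automorphisms}, J. Mod. Dyn. 20 (2024).

\bibitem{KP} M. Kalka, G. Patrizio, {\it Locally Monge-Amp\`ere parabolic foliations}, arXiv:1311.1226.

\bibitem{Ko} T. Koike, {\it Holomorphic foliation associated with a semi-positive class of numerical dimension one}, arXiv:2110.04864.

\bibitem{KU} T. Koike, T. Uehara, {\it A gluing construction of K3 surfaces}, arXiv preprint, 2019.

\bibitem{No} K. Nomizu, {\it On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960).

\bibitem{O1} OpenAI, {\it The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, {\it Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, 2026, github.com/openai/math.

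\bibitem{SSV} N. Sibony, A. Soldatenkov, M. Verbitsky, {\it Rigid currents on compact hyperk\"ahler manifolds}, arXiv:2303.11362.

\bibitem{Si} I. M. Singer, {\it Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. 13 (1960).

\bibitem{St} H. Sterk, {\it Finiteness results for algebraic K3 surfaces}, Math. Z. 189 (1985).

\bibitem{To} V. Tosatti, {\it Semipositive line bundles and $(1,1)$-classes}, arXiv:2309.00580.

\bibitem{Ve} M. Verbitsky, {\it Hyperk\"ahler SYZ conjecture and semipositive line bundles}, Geom. Funct. Anal. 19 (2010).

\bibitem{WZ} H. Wu, F. Zheng, {\it Compact K\"ahler manifolds with nonpositive bisectional curvature}, J. Differential Geom. 61 (2002).

\bibitem{Ya} S.-T. Yau, {\it On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
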